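\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\QT}{\operatorname{QT}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
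\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}

\title{Real rank and stable rank of pure $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L80, 46L85}
\keywords{Real rank; stable rank; strict comparison; pure $C^*$-algebra; higher-rank graph}

\begin{document}

\begin{abstract}
We determine the real rank and the stable rank of every pure $C^*$-algebra, and so of
every $\Zz$-stable one, without assuming simplicity, separability, nuclearity or
finiteness. We prove that the real rank is at most one. It is zero if and only if
projections separate the ideals of the stabilisation, the algebra is $K_0$-liftable, and
$K_0$ is dense in the affine functions on the quasitraces of each unital corner. We show
that the stable rank is $1$, $2$ or $\infty$, and that it is $1$ if and only if all
quotients are finite and all index maps vanish. Apart from the upper bound on the real
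rank, these results need only strict comparison and the Global Glimm Property. In
particular, every simple $C^*$-algebra with strict comparison is purely infinite or has
stable rank one. We illustrate the results with higher-rank graph algebras.
\end{abstract}

\maketitle

\section{Introduction}
Rieffel's stable rank \cite{Rie1} and Brown and Pedersen's real rank \cite{BroPed} carry
covering dimension over to $C^*$-algebras. Their lowest values, stable rank one and real
rank zero, are among the most frequently used hypotheses in the subject. For sufficiently
regular simple algebras we know when they hold. R{\o}rdam \cite{Ror2} showed that a
simple, unital, finite $C^*$-algebra that absorbs the Jiang--Su algebra $\Zz$ has stable
rank one. If it is also exact, then it has real rank zero precisely when its $K_0$-group
is dense in the affine functions on its traces. In this paper we compute both ranks for
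algebras with ideals.

The existing criteria for non-simple algebras treat finite and infinite algebras
separately. Pasnicu and R{\o}rdam \cite{PasRor} proved that a separable purely infinite
$C^*$-algebra has real rank zero if and only if it has topological dimension zero and is
$K_0$-liftable. For algebras already known to have stable rank one, Coward, Elliott and
Ivanescu \cite{CEI} characterised real rank zero in terms of the Cuntz semigroup. Pask,
Sierakowski and Sims \cite{PSS} translated the Pasnicu--R{\o}rdam criterion into a
condition on $2$-graphs (see also \cite{Pas}), and showed by example that this condition
is not sufficient once pure infiniteness is dropped. Higher-rank graph algebras, like many
non-simple algebras arising from dynamics, can have both finite and infinite subquotients.
So one wants a criterion that does not depend on telling them apart.

The natural setting for such a criterion is Winter's class of \emph{pure} $C^*$-algebras
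\cite{Win}, whose Cuntz semigroups are almost unperforated and almost divisible. It
contains all $\Zz$-stable algebras \cite{Ror2, APT}, all purely infinite algebras, and all
algebras that have finite nuclear dimension and the Global Glimm Property \cite{APTV}. For
most of the paper we assume less, namely strict comparison and the Global Glimm Property.

Under these two assumptions we prove that $A$ has real rank zero if and only if three
conditions hold (Theorem~\ref{thm:rr0}): projections separate the ideals of $A \otimes
\Kk$; the algebra $A$ is $K_0$-liftable; and for each unital corner $B$ of $A \otimes
\Kk$, the image of $K_0(B)$ is dense in the affine functions on the quasitraces of $B$.
The third condition is vacuous for purely infinite algebras, and the first two are
automatic for simple unital ones. So the theorem contains the criteria of both
\cite{PasRor} and \cite{Ror2}. We then show that every pure $C^*$-algebra has real rank at
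most one (Theorem~\ref{thm:rr1}), which completes the computation of the real rank. This
bound is due to Beggs and Evans \cite{BegEva} for stable algebras and to Phillips
\cite{Phi} for $\Oo_\infty$-stable algebras.

The description of the stable rank is parallel, with index maps in place of exponential
maps (Theorem~\ref{thm:sr}). The stable rank is one if and only if every quotient of $A$ is
finite and $K_0(I) \to K_0(A)$ is injective for every ideal $I$. It is infinite if and only
if $A$ has a nonzero unital properly infinite quotient, and it is two in all other cases.
We are not aware of earlier proofs of any of these three theorems even for $\Zz$-stable
algebras; for a partial result on stable rank in that case see \cite{Rob}.

There is also a consequence for simple algebras: strict comparison alone forces a simple
$C^*$-algebra to be purely infinite or of stable rank one (Corollary~\ref{cor:simple}). Lin
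\cite{Lin} proved this dichotomy under the additional assumption of almost divisibility.
For separable, unital, nuclear algebras it follows from the recent solution of the unital
Toms--Winter conjecture \cite{OA2}. Together with a theorem of Thiel \cite{Thi}, our
version shows that almost divisibility is automatic in the separable, unital,
infinite-dimensional case, with no nuclearity assumption.

Our main tool is a cancellation theorem for operators between Hilbert modules
(Theorem~\ref{thm:cancel}). The $K$-theoretic hypotheses solve the relevant lifting
problems after a large summand has been added, and the difficulty is to remove that
summand. Small summands can be removed by a general-position argument, as in Rieffel's
cancellation theorem \cite{Rie2}. But a large summand need not be a direct sum of small
ones. We get around this by enlarging it further: Kasparov's stabilisation theorem turns it
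into a direct sum of copies of a single small, usually non-projective, module, and we
remove these one at a time. Where the algebra is infinite, being small does not guarantee
general position. There we use Lemma~\ref{lem:gp}, a relative of Kirchberg and R{\o}rdam's
matrix diagonalisation property \cite{KirRor}. That property was recently established for
all purely infinite algebras in \cite{OA1}, but we do not rely on this. We finish with
examples showing that the conditions in our theorems are independent, and with an
application to $2$-graphs.

\section{Preliminaries and notation}\label{sec:prelims}
We write $\tilde{A}$ for the minimal unitisation of a $C^*$-algebra $A$, and $\Mm(A)$ for
its multiplier algebra. The real rank of $A$ is the least $n$ for which the self-adjoint
tuples $(x_0, \dots, x_n)$ in $\tilde{A}$ with $\sum x_i^2$ invertible are dense among all
self-adjoint tuples. The stable rank is the least $n$ for which the columns $T \in
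\tilde{A}^n$ with $T^*T$ invertible are dense. We say that $A$ is \emph{finite} if every
isometry in $\tilde{A}$ is unitary. For $a \in A_+$ we put $\her(a) := \overline{aAa}$.

For the Cuntz semigroup $\Cu(A)$ we refer to \cite{APT}. We write $[a]$ for the class of $a
\in (A \otimes \Kk)_+$, and $a \precsim b$ for $[a] \le [b]$. We write $\bx' \ll \bx$ if
$\bx = [a]$ and $\bx' \le [(a - \eps)_+]$ for some $\eps > 0$. Both addition and suprema of
increasing sequences are compatible with this relation. We use the following standard facts
throughout; for the third see \cite[Proposition~2.4]{Ror1}.
\begin{itemize}
\item[(C1)] We have $[x^*x] = [xx^*]$ and $[a + b] \le [a] + [b]$, with equality in the
    latter if $ab = 0$. If $a \le b + \eps$, then $(a - \eps)_+ \precsim b$.
\item[(C2)] Let $b, c \ge 0$ and $t > 0$. If, in a faithful representation, $\langle c\xi,
    \xi\rangle \ge t\|\xi\|^2$ for all $\xi$ in the range of $b$, then $tb \le b^{1/2} c
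    b^{1/2}$, and so $b \precsim c$.
\item[(C3)] If $b \precsim a$ and $\eps > 0$, then there exists $x$ with $x^*x = (b -
    \eps)_+$ and $xx^* \in \her(a)$.
\end{itemize}

Let $\hat{A}$ be the spectrum of $A$. We extend each $\pi \in \hat{A}$ to $\Mm(A)$, and
omit $\pi$ from the notation when elements act on its Hilbert space $\Hh_\pi$. For a
hereditary subalgebra $D$ we put $\Hh_\pi(D) := \overline{\pi(D)\Hh_\pi}$. The
\emph{support} of an element, a hereditary subalgebra or a Cuntz class is the open set of
all $\pi \in \hat{A}$ on which it does not vanish. We say that it \emph{covers} a set $F
\subseteq \hat{A}$ if its support contains $F$, and that it is \emph{full} if it covers
$\hat{A}$. The sets $\{\pi : \|\pi(a)\| \ge \eps\}$ with $\eps > 0$ are compact
\cite[3.3.7]{Dix}.
\begin{itemize}
\item[(C4)] If $\bx' \ll \bx$ and $\supp \bx \subseteq \supp \by$, then $\bx' \le M\by$ for
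    some integer $M$.
\end{itemize}
If $D$ covers a compact set $F$, then so does some $a \in D_+$, and hence so does $(a -
\eps)_+$ for small $\eps$. The positive contraction $c = \min(a/\eps, 1)$ then has $1$ as
an eigenvalue in every $\pi \in F$. We describe this by saying that $c$ \emph{peaks} on
$F$.

\begin{defn}
A $C^*$-algebra $A$ has \emph{strict comparison} if $(n+1)\bx \le n\by$ implies $\bx \le
\by$ in $\Cu(A)$. It is \emph{pure} if in addition, whenever $\bx' \ll \bx$ and $n \ge 1$,
there exists $\bz$ with $n\bz \le \bx$ and $\bx' \le (n+1)\bz$. It has the \emph{Global
Glimm Property} if, whenever $\bx' \ll \bx$, there exists $\bz$ with $2\bz \le \bx$ and
$\supp \bx' \subseteq \supp \bz$.
\end{defn}

The last condition is equivalent to the usual one by \cite{ThiVil}. It holds for pure
algebras. It also holds for simple non-elementary algebras, because their nonzero
hereditary subalgebras contain nonzero elements of square zero. All three properties are
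Morita invariant and pass to hereditary subalgebras and quotients.

\begin{lemma}\label{lem:divide}
Suppose that $A$ has strict comparison and the Global Glimm Property. Let $\bx, \by \in
\Cu(A)$ and $N \ge 1$.
\begin{itemize}
\item[(i)] If $\bx$ and $\by$ cover a compact set $F$, then there exists $\bz$ covering $F$
    with $N\bz \le \bx$ and $N\bz \le \by$.
\item[(ii)] There exists $\bz$ with $\supp\bz = \supp\bx$ and $N\bz \le \bx$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), write $\bx = [a]$. The intersection of $\her(a)$ with the ideal generated by $\by$
covers $F$. So (C4) gives $\bx_1 \le \bx$ covering $F$ with $\bx_1 \le M\by$ for some $M$.
Repeated use of the Global Glimm Property gives $\bz$ covering $F$ with $(M+1)N\bz \le
\bx_1$. Then $N\bz \le \by$ by strict comparison.

For (ii), write $\supp\bx$ as a union of compact sets $F_1, F_2, \dots$, and use (i) to
choose $\bz_j$ covering $F_j$ with $2^{j+1}N\bz_j \le \bx$. For each $m$ we have $2^{m+1}
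\sum_{j \le m} N\bz_j \le (2^m - 1)\bx$, and so $\sum_{j \le m} N\bz_j \le \bx$. Take $\bz
:= \sum_j \bz_j$.
\end{proof}

The next lemma is how we usually apply strict comparison. We regard $\Cu(A)$ as an ideal of
$\Cu(\tilde{A})$.

\begin{lemma}\label{lem:compare}
Suppose that $A$ has strict comparison. Let $\bx \in \Cu(A)$ and $\by, \bu \in
\Cu(\tilde{A})$. Each of the following implies that $\bx \le \by$.
\begin{itemize}
\item[(i)] We have $(k+1)\bx \le k\by$ for some $k$.
\item[(ii)] We have $2\bu \le \by + \bu$, and there are integers $M$ and $n$ with $\bu \le
    M\by$ and $(n+1)\bx \le n\bu$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose (i) holds, write $\bx = [a]$ and $\by = [b]$, and fix $\eps > 0$. By (C3),
$(k+1)[(a - \eps)_+] = [c]$ for some $c \in \her(b \otimes 1_k)$. The entries of $c$ lie in
the ideal $A \otimes \Kk$. The sum $b'$ of its diagonal entries belongs to $\her(b)$ and
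satisfies $[c] \le k[b']$. Strict comparison in $A$ gives $[(a - \eps)_+] \le [b'] \le
\by$. Hence $\bx \le \by$.

Suppose (ii) holds. By induction $(m+1)\bu \le m\by + \bu$, so $m\bu \le (m + M)\by$ for
all $m$. With $m = M + 1$ we obtain $(mn + M + 1)\bx \le mn\bu \le (mn + M)\by$, and (i)
applies.
\end{proof}

For unital $B$ we write $\QT(B)$ for the compact convex set of normalised $2$-quasitraces
on $B$, and $d_\tau$ for the functional on $\Cu(B)$ induced by $\tau \in \QT(B)$
\cite{BlaHan}. For each $\bx$, the function $\tau \mapsto d_\tau(\bx)$ is the supremum of
an increasing sequence of continuous affine functions. We need the following form of strict
comparison, which includes the case $\QT(B) = \emptyset$; see
\cite[Proposition~3.2]{Ror2}, \cite[Section~4]{ERS} and \cite[Section~5.2]{APT}.
\begin{itemize}
\item[(C5)] Let $B$ be unital with strict comparison. If $\by$ is full and $d_\tau(\bx) <
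    d_\tau(\by)$ for all $\tau \in \QT(B)$, then $\bx \le \by$.
\end{itemize}

For Hilbert $B$-modules $X$ and $Y$ we write $\Ll(X, Y)$ and $\Kk(X, Y)$ for the
adjointable and the compact operators \cite{Lan}, and $S \equiv T$ means that $S - T$ is
compact. We regard compact operators between several modules as elements of $\Kk(X \oplus Y
\oplus \dots \oplus B)$. This algebra is Morita equivalent to $B$, and we identify its
spectrum and Cuntz semigroup with those of $B$. A module $X$ is countably generated if and
only if $\Kk(X)$ is $\sigma$-unital. In that case $[X] \in \Cu(B)$ denotes the class of a
strictly positive element of $\Kk(X)$, and every Cuntz class has this form.

\section{Cancellation for Hilbert modules}\label{sec:cancel}
In this section we show that a compact perturbation problem which can be solved after
stabilising can be solved without stabilising, provided that the modules involved are full.

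\begin{thm}\label{thm:cancel}
Suppose that $B$ has strict comparison and the Global Glimm Property. Let $X$ and $Y$ be
full, countably generated Hilbert $B$-modules, and let $V \in \Ll(X, Y)$. Suppose that
there are a Hilbert $B$-module $H$ and an invertible $G \in \Ll(X \oplus H, Y \oplus H)$
with $G \equiv V \oplus 1$. Then there is an invertible $W \in \Ll(X, Y)$ with $W \equiv
V$.
\end{thm}

We need three lemmas. The first builds hereditary subalgebras from vectors that are chosen
separately in each irreducible representation.

\begin{lemma}\label{lem:positive}
Let $D$ be a hereditary subalgebra of a $C^*$-algebra $B$, and let $y \in \Mm(B)$ be
self-adjoint. Let $U$ be the set of $\pi \in \hat{B}$ such that $\langle y\xi, \xi\rangle >
0$ for some $\xi \in \Hh_\pi(D)$. Then $U$ is open. Each compact $F \subseteq U$ is covered
by a hereditary subalgebra $D' \subseteq D$ such that $\langle y\xi, \xi\rangle \ge 0$ for
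all $\pi \in \hat{B}$ and $\xi \in \Hh_\pi(D')$.
\end{lemma}
\begin{proof}
For $a \in D_+$ let $U_a$ be the support of $(aya)_+$. This is the set of $\pi$ for which
$\langle y\xi, \xi\rangle > 0$ for some $\xi$ in the closed range of $\pi(a)$. So $U =
\bigcup_a U_a$, and $U_a \cup U_{a'} \subseteq U_{a + a'}$. Choose $a$ with $F \subseteq
U_a$ and put $x := a(aya)_+$. Then $x^*yx = (aya)_+^3$, so $D' := \her(xx^*)$ is as
required.
\end{proof}

For hereditary subalgebras $D_1, D_2$ of $B$ and $z \in \Mm(B)$, we write $\|D_1 z D_2\|$
for the supremum of $\|d_1 z d_2\|$ over contractions $d_i \in D_i$.

\begin{lemma}\label{lem:gp}
Suppose that $B$ has strict comparison and the Global Glimm Property. Let $p \in \Mm(B)$ be
a projection, let $z \in \Mm(B)$, and let $D \subseteq B$ be hereditary. Suppose that $pBp$
and $D$ cover compact sets $F_1$ and $F_2$ respectively. Then for each $\gamma > 0$ there
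are hereditary subalgebras $D_1 \subseteq pBp$ and $D_2 \subseteq D$, covering $F_1$ and
$F_2$ respectively, with $\|D_1 z D_2\| \le 2\gamma$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:divide}(i) and (C3), $D$ contains orthogonal positive contractions $c$
and $c'$ that have the same support and peak on $F_2$. Let $U$ be the set of $\pi$ for
which there is a unit vector $\xi \in \Hh_\pi(D)$ with $\|pz\xi\| < \gamma$. It is open by
Lemma~\ref{lem:positive}. Let $I$ be the ideal with support $U$.

Fix $\pi \in F_1 \setminus U$. Then $pz$ is bounded below on $\Hh_\pi(D)$. The closed range
of $\pi(c)$ is either zero or, because of $c'$, a proper subspace of $\Hh_\pi(D)$. In both
cases its image under $pz$ is a proper closed subspace of $p\Hh_\pi$. So there is a unit
vector $\zeta \in p\Hh_\pi$ with $cz^*\zeta = 0$. Lemma~\ref{lem:positive}, applied to
$\gamma^2 - zcz^*$, now gives $e_1 \in pBp$ that peaks on $F_1 \setminus U$ and satisfies
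\[
\|e_1^{1/2} z c^{1/2}\| \le \gamma.
\]
The compact set $\{\pi \in F_1 : \|\pi(e_1)\| \le 1/2\}$ lies in $U$, so some $e_2 \in pIp$
peaks on it. Put $e := e_1 + e_2$. Then $D_1 := \her((e - 1/2)_+)$ covers $F_1$.

We claim that for each $\pi \in F_2$ there is a unit vector $\xi \in \Hh_\pi(D)$ with
$\langle ez\xi, z\xi\rangle < 2\gamma^2$. If $\pi \in U$, this holds because $e \le 2p$. If
$\pi \notin U$, then $\pi(e_2) = 0$, and any unit vector fixed by $c$ will do. By
Lemma~\ref{lem:positive} there is a hereditary $D_2 \subseteq D$ covering $F_2$ such that
$\langle ez\xi, z\xi\rangle \le 2\gamma^2\|\xi\|^2$ for all $\pi$ and all $\xi \in
\Hh_\pi(D_2)$. The projection onto $\Hh_\pi(D_1)$ is at most $2\pi(e)$, so $\|D_1 z D_2\|
\le 2\gamma$.
\end{proof}

The third lemma says that two embeddings of a small module are conjugate.

\begin{lemma}\label{lem:conjugate}
Suppose that $B$ has strict comparison and the Global Glimm Property. Let $E$ and $Z$ be
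countably generated Hilbert $B$-modules, and let $v, w \in \Ll(Z, E)$ be isometries with $v
\equiv w$. Put $P := 1 - vv^*$ and $Q := 1 - ww^*$. Suppose that $PE$ and $QE$ are full and
that $4[Z] \le [QE]$. Then there is an invertible $g \in 1 + \Kk(E)$ with $gv = w$.
\end{lemma}
\begin{proof}
Let $\mathcal{U}$ be the set of $u \in w + \Kk(Z, E)$ with $u^*u$ invertible. If $u \in
\mathcal{U}$ and $u' \in \mathcal{U}$ is close to $u$, then $1 + (u' - u)(u^*u)^{-1}u^*$ is
an invertible element of $1 + \Kk(E)$ that carries $u$ to $u'$. So the orbits of the group
of such elements are open, and it suffices to join $v$ to $w$ by a path in $\mathcal{U}$.
Put
\[
\delta := 1/200, \qquad d := v - w, \qquad b := (d^*d - \delta^2)_+,
\]
and let $F := \{\pi : \|\pi(d^*d)\| \ge \delta^2/2\}$. By (C4), $[b]$ is dominated by a
multiple of any class that covers $F$.

We first move $v$ so that it is almost orthogonal to part of $QE$. Lemma~\ref{lem:gp} gives
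hereditary subalgebras $D_1 \subseteq P\Kk(E)P$ and $D_2 \subseteq Q\Kk(E)Q$, both covering
$F$, with $\|D_1D_2\| \le \delta$. By Lemma~\ref{lem:divide}(i) and (C3) there are $x_1,
x_2$ with $x_ix_i^* \in D_i$ such that $x_1^*x_1 = x_2^*x_2$ covers $F$. Let $x :=
x_1x_2^*$, and put $t := x\max(|x|, \eps)^{-1}$ for a small $\eps > 0$. Then $tt^* \in
D_1$, and $a := |t| \in D_2$ peaks on $F$. We have
\[
v^*t = 0, \qquad aw = 0, \qquad \|at\| \le \delta.
\]
For $\theta \in [0,1]$ let $v_\theta := (1 - \theta a^2)v + \theta tav$. Since $(1 -
\lambda)^2 + \lambda^2 \ge 1/2$ for real $\lambda$,
\begin{equation}\label{eq:path}
v_\theta^*v_\theta
    = v^*\big((1 - \theta a^2)^2 + \theta^2a^4\big)v - 2\theta^2\operatorname{Re}(v^*a^2tav)
    \ge \tfrac{1}{2} - 2\delta.
\end{equation}
So $v$ is joined to $v_1$ in $\mathcal{U}$. As $aw = 0$, the difference $d_1 := v_1 - w$
equals $(1 - a^2 + ta)d$. Hence
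\begin{equation}\label{eq:d1}
d_1^*d_1 \le 4d^*d \le 4b + 4\delta^2.
\end{equation}
Let $R := Qv_1v_1^*Q = Qd_1d_1^*Q$. For each $\pi \in F$ there is a unit vector $\xi$ with
$a\xi = \xi$. It satisfies $Q\xi = \xi$ and $v_1^*\xi = v^*at^*a\xi$, so $\langle R\xi,
\xi\rangle \le \delta^2$.

Next we show that the part of $QE$ that is almost orthogonal to $v_1$ is large. Let $\psi$
be the function that is $1$ on $[0, 4\delta^2]$, is $0$ on $[9\delta^2, \infty)$ and is
linear in between. Let $q$ be strictly positive in $Q\Kk(E)Q$, and put $k :=
\psi(R)q\psi(R)$. The preceding paragraph shows that $k$ covers $F$. We have $q \le 2k +
2(1 - \psi(R))q(1 - \psi(R))$, and the last term is Cuntz below $(R - 4\delta^2)_+$. By
\eqref{eq:d1} and (C1),
\[
[(R - 4\delta^2)_+] = [(d_1^*Qd_1 - 4\delta^2)_+] \le [b].
\]
Therefore $4[b] \le 4[Z] \le [q] \le [k] + [b]$. Lemma~\ref{lem:compare}(ii), with $\bu =
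2[b]$, gives $b \precsim k$. By (C3) there exists $s \in \Kk(Z, E)$ with $s^*s = (b -
\delta^2)_+$ and $ss^* \in \her(k)$. Since $\|s\| \le 2$, we have
\[
w^*s = 0, \qquad \|v_1^*s\| = \|s^*Rs\|^{1/2} \le 6\delta, \qquad
d_1^*d_1 \le 4s^*s + 8\delta^2.
\]

Finally we check that the segments from $v_1$ to $v_1 + s$, from $v_1 + s$ to $w + s$, and
from $w + s$ to $w$ lie in $\mathcal{U}$. For the first, \eqref{eq:path} gives $|v_1 +
\theta s|^2 \ge 1/2 - 14\delta > 0$. For the third, $|w + \theta s|^2 \ge 1$. For the
second, put $u := w + \theta d_1 = (1 - \theta)w + \theta v_1$. Then
\[
1 = w^*w \le 2u^*u + 2d_1^*d_1 \le 8(u^*u + s^*s) + 16\delta^2.
\]
As $\|u^*s\| \le 6\delta$, it follows that $|u + s|^2 \ge (1 - 16\delta^2)/8 - 12\delta >
0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
The operator $G - V \oplus 1$ is a limit of finite sums of rank-one operators. Let $H_0$ be
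the closed submodule of $H$ generated by the $H$-components of the countably many vectors
involved. Then $G$ and $G^*$ restrict to mutually adjoint operators between $X \oplus H_0$
and $Y \oplus H_0$, and both restrictions are bounded below. So we may assume that $H$ is
countably generated.

By Lemma~\ref{lem:divide}(ii) there is a full, countably generated module $Z$ with $4[Z]
\le [Y]$. It implements a Morita equivalence between $B$ and the $\sigma$-unital algebra
$\Kk(Z)$. Kasparov's stabilisation theorem \cite[Theorem~6.2]{Lan}, applied over $\Kk(Z)$,
gives $H \oplus Z^\infty \cong Z^\infty$. Replacing $G$ by $G \oplus 1$, we may assume that
$H = Z^\infty$. The compact operator $G - V \oplus 1$ is the norm limit of its compressions
to operators from $X \oplus Z^n$ to $Y \oplus Z^n$, and invertibility is an open condition.
So we may assume that $H = Z^n$ for some $n$.

It remains to lower $n$ by one when $n \ge 1$. Let $w'$ and $w$ be the inclusions of the
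last copy of $Z$ in $X \oplus Z^n$ and $Y \oplus Z^n$. Put $c := |Gw'|$ and $v :=
Gw'c^{-1}$. Then $v$ is an isometry and $v \equiv w$. The orthogonal complement of its
range is $(G^*)^{-1}(X \oplus Z^{n-1})$, which is full. The orthogonal complement of the
range of $w$ is $Y \oplus Z^{n-1}$. Lemma~\ref{lem:conjugate} gives an invertible $g \equiv
1$ with $gGw' = wc$. Hence
\[
gG = \begin{pmatrix} G' & 0 \\ * & c \end{pmatrix}
\]
for some $G' \in \Ll(X \oplus Z^{n-1}, Y \oplus Z^{n-1})$ with $G' \equiv V \oplus 1$.
Since $gG$ and $c$ are invertible, so is $G'$.
\end{proof}

\begin{rmk}
Taking $X$, $Y$ and $H$ finitely generated and projective, and $V = 0$, we see that full
projections in $B \otimes \Kk$ with the same $K_0$-class are equivalent. This is due to
Cuntz \cite{Cun} for properly infinite projections and to Jiang \cite{Jia} for unital
$\Zz$-stable algebras.
\end{rmk}

\section{Real rank zero}\label{sec:rr0}
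We now characterise real rank zero. Following \cite{PasRor}, we call $A$
\emph{$K_0$-liftable} if $K_1(I) \to K_1(A)$ is injective for every ideal $I$ of $A$. For
unital $B$, the pairing between $K_0(B)$ and $\QT(B)$ gives a homomorphism from $K_0(B)$ to
the Banach space $\Aff(\QT(B))$ of continuous real affine functions. We take this space to
be zero if $\QT(B)$ is empty.

\begin{thm}\label{thm:rr0}
Let $A$ be a $C^*$-algebra with strict comparison and the Global Glimm Property. Then $A$
has real rank zero if and only if all of the following hold.
\begin{itemize}
\item[(i)] Every ideal of $A \otimes \Kk$ is generated by its projections.
\item[(ii)] The algebra $A$ is $K_0$-liftable.
\item[(iii)] For every nonzero projection $p \in A \otimes \Kk$, the algebra $B = p(A
    \otimes \Kk)p$ is such that $K_0(B)$ has dense image in $\Aff(\QT(B))$.
\end{itemize}
\end{thm}

The proof rests on the following lifting result for projections. Condition~(iii) is used to
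divide the stabilising summand between the range and the kernel of a stable lift, so that
Theorem~\ref{thm:cancel} can remove it.

\begin{prop}\label{prop:lift}
Let $B$ be a unital $C^*$-algebra with strict comparison and the Global Glimm Property such
that $K_0(B)$ has dense image in $\Aff(\QT(B))$. Let $X$ be a full, countably generated
Hilbert $B$-module, and let $h \in \Ll(X)$ be self-adjoint with $h^2 \equiv h$. If the
class of $\exp(2\pi ih)$ in $K_1(\Kk(X))$ is zero, then there is a projection $p \in
\Ll(X)$ with $p \equiv h$.
\end{prop}
\begin{proof}
The image of $h$ in $\Ll(X)/\Kk(X)$ is a projection. Its class is killed by the exponential
map, so it comes from $K_0(\Ll(X))$. A projection that is homotopic to a liftable one is
liftable. So for some $j$, the operator $h \oplus 1 \oplus 0$ on $X \oplus X^j \oplus X^j$
is a compact perturbation of a projection. By Kasparov's theorem the same is true of
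$\tilde{h} := h \oplus 1 \oplus 0$ on $X \oplus B^\infty \oplus B^\infty$; say $\tilde{h} +
C$ is a projection with $C$ compact. For large $m$, the compression $C_m$ of $C$ to $X
\oplus B^m \oplus B^m$ is within $1/4$ of $C$. Then $\tilde{h} + C_m$ is reduced by this
summand and has a spectral gap at $1/2$. Since $B$ is unital, the identity operator of
$B^{2m}$ is compact. So functional calculus gives a projection $P$ on $X \oplus B^{2m}$
with $P \equiv h \oplus 0$. Let $X_1$ be its range and $X_0$ its kernel.

As $X$ is full, there exists $c > 0$ with $d_\tau([X]) \ge 5c$ for all $\tau \in \QT(B)$.
Thus $d_\tau([X_1]) + d_\tau([X_0]) \ge 2m + 5c$. By compactness of $\QT(B)$ there are
$f_0, f_1 \in \Aff(\QT(B))$ with $f_i(\tau) \le d_\tau([X_i])$ and $f_0 + f_1 > 2m + 4c$.
Choose $\alpha_1 \in K_0(B)$ whose image is at distance less than $c$ from $f_1 - 2c$, and
put $\alpha_0 := 2m[1] - \alpha_1$. Then
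\begin{equation}\label{eq:alpha}
\tau(\alpha_i) + c < d_\tau([X_i]) \quad\text{ for $i = 0, 1$ and all $\tau \in \QT(B)$.}
\end{equation}
For large $l \ge 1$ there are finitely generated projective modules $N_0$ and $N_1$, with
$K_0$-classes $\alpha_0 + l[1]$ and $\alpha_1 + l[1]$, such that $N_0 \oplus N_1 \cong
B^n$, where $n := 2m + 2l$. Lemma~\ref{lem:divide}(ii) gives a full $\bz \in \Cu(B)$ with
$d_\tau(\bz) \le c$ for all $\tau$. By \eqref{eq:alpha} and (C5),
\[
[N_i] + \bz \le [X_i \oplus B^l].
\]
Write $\bz = [z]$. Since $\hat{B}$ is compact, $(z - \eps)_+$ is full for small $\eps$. So
(C3) shows that $X_i \oplus B^l \cong Y_i \oplus N_i$ for full modules $Y_0$ and $Y_1$.

Put $Y := Y_0 \oplus Y_1$, and let $e$ be the projection of $Y$ onto $Y_1$. The
isomorphisms above combine to give a unitary
\[
G : X \oplus B^n \cong (X_0 \oplus B^l) \oplus (X_1 \oplus B^l) \cong Y \oplus B^n
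\]
with $G^*(e \oplus 0)G \equiv h \oplus 0$. Let $V \in \Ll(X, Y)$ be its upper left entry.
All operators into or out of $B^n$ are compact. Hence $G \equiv V \oplus 1$, $V^*V \equiv
1$ and $V^*eV \equiv h$. Theorem~\ref{thm:cancel} gives an invertible $W \equiv V$. Then $U
:= W|W|^{-1}$ is a unitary with $U \equiv V$, and we take $p := U^*eU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rr0}]
First suppose that $A$ has real rank zero. Then so does every hereditary subalgebra of $A
\otimes \Kk$, and projections lift from quotients \cite{BroPed}. This gives (i) and (ii);
see \cite[Section~3]{PasRor}. Let $B$ be as in (iii) and let $q \in B$ be a nonzero
projection. By Lemma~\ref{lem:divide}, $qBq$ has no nonzero finite-dimensional
representation. A theorem of Perera and R{\o}rdam \cite{PerRor} then gives, for each $n$, a
unital homomorphism into $qBq$ from a finite direct sum of matrix algebras of size at least
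$n$. So for $t \in [0,1]$ there is a projection $q' \le q$ with $|\tau(q') - t\tau(q)| \le
1/n$ for all $\tau \in \QT(B)$. The closure of the image of $K_0(B)$ therefore contains the
real span of the functions $\tau \mapsto \tau(q)$. Self-adjoint elements with finite
spectrum are dense, so it contains the span of the functions $\tau \mapsto \tau(b)$ with $b
\in B$ self-adjoint. This span contains the constants and separates points, so it is dense
in $\Aff(\QT(B))$.

Now suppose that (i)--(iii) hold. We must approximate a self-adjoint $a \in \tilde{A}$ by
invertible self-adjoint elements. If $A$ is nonunital, we may assume that the scalar part
of $a$ is nonzero. Then $f := (\eps - |a|)_+$ belongs to $A$ for all small $\eps > 0$. Let
$h := g(a)$, where $g$ is $0$ on $(-\infty, -\eps/2]$, is $1$ on $[\eps/2, \infty)$ and is
linear in between. It suffices to find a projection $p \in h + \her(f)$. Indeed, $p$ then
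commutes with $(|a| - \eps)_+$, and
\[
(2p - 1)\big((|a| - \eps)_+ + \eps\big) = \operatorname{sign}(a)(|a| - \eps)_+ + \eps(2p - 1)
\]
is self-adjoint, invertible and within $2\eps$ of $a$. We may assume that $h \ne h^2$.

The support of $h - h^2$ lies in the compact set $\{\pi : \|\pi(f)\| \ge \eps/2\}$. By (i),
this set is covered by a projection $r \in A \otimes \Kk$ with $\supp r \subseteq \supp f$.
Let $J$ be the ideal of $A$ whose support is the compact set $\supp r$. Then $h - h^2 \in
\her(f) \cap J$, and some positive $d \in \her(f) \cap J$ is full in $J$. Let
\[
D := \her\big(d + hdh + (h - h^2)\big) \subseteq \her(f) \cap J.
\]
The closed right ideal generated by $D$ is generated by $d$, $hd$ and $h - h^2$. It is
invariant under $h$ because $h^2d = hd - (h - h^2)d$. Hence $hD \subseteq D$.

Regard $A$ as a corner of $A \otimes \Kk$. Put $B := r(A \otimes \Kk)r$ and $X :=
\overline{D(A \otimes \Kk)r}$. Then $X$ is a full Hilbert $B$-module with $\Kk(X) = D$, so
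it is countably generated, and $h$ acts on it with $h^2 \equiv h$. The unitary $\exp(2\pi
ih) \in 1 + D$ is homotopic to $1$ in $\tilde{A}$. By (ii) its class in $K_1(J)$ is zero.
Since $D$ is a full hereditary subalgebra of $J$, the map $K_1(D) \to K_1(J)$ is an
isomorphism \cite{Exe}, so its class in $K_1(D)$ is zero too. By (iii) and
Proposition~\ref{prop:lift}, there is a self-adjoint $d' \in D$ such that $p := h + d'$
acts on $X$ as a projection. The element $p^2 - p$ belongs to $D = \Kk(X)$ and acts as zero
on $X$. So $p$ is a projection in $\tilde{A}$.
\end{proof}

\section{Real rank at most one}\label{sec:rr1}
In this section we show that a pure $C^*$-algebra that fails one of the conditions of
Theorem~\ref{thm:rr0} has real rank exactly one.

\begin{thm}\label{thm:rr1}
Every pure $C^*$-algebra has real rank at most one.
\end{thm}

Given two self-adjoint elements, we will use a small perturbation to move the kernel of one
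off the kernel of the other. This requires space that is almost orthogonal to both kernels,
and two lemmas provide it. For $\eta > 0$ let $\varphi_\eta(t) := \min\big(1, (2 -
2|t|/\eta)_+\big)$. This function is $1$ on $[-\eta/2, \eta/2]$, vanishes outside $(-\eta,
\eta)$, and increases with $\eta$. The first lemma makes the approximate kernel
$\varphi_\eta(x)$ small. It is the only place where we need purity rather than the Global
Glimm Property.

\begin{lemma}\label{lem:thin}
Let $A$ be pure, and let $x \in \tilde{A}$ be self-adjoint. Suppose that $\eps > 0$ and
$\varphi_\eps(x) \in A$. For each $N \ge 1$ there are a self-adjoint $x' \in x + A$ and
$\eta \in (0, \eps)$ such that $\|x' - x\| < \eps$ and $N[\varphi_\eta(x')] \le
[\varphi_\eps(x)]$.
\end{lemma}
\begin{proof}
Put $\beta := \eps/4$ and $\delta := \beta/100$. We find a self-adjoint $x' \in x + A$ with
$\|x' - x\| \le \beta$ and
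\begin{equation}\label{eq:thin}
15[\varphi_\delta(x')] \le 13[\varphi_\eps(x)].
\end{equation}
This is enough. Repeating the step with $(x', \delta)$ in place of $(x, \eps)$, $n$ times
in all, moves $x$ by less than $\eps$ and gives $15^n[\varphi_\eta(x')] \le
13^n[\varphi_\eps(x)]$. Strict comparison completes the proof once $15^n \ge N(13^n + 1)$.

By purity there exists $\bz$ with $3\bz \le [\varphi_{4\delta}(x)]$ and
$[\varphi_{3\delta}(x)] \le 4\bz$. Since $[\varphi_{2\delta}(x)] \ll
[\varphi_{3\delta}(x)]$, property (C3) and functional calculus give positive contractions
$e, \rho \in \her(\varphi_{4\delta}(x))$ with
\[
\rho e = e, \qquad [\rho] \le \bz, \qquad [\varphi_{2\delta}(x)] \le 4[e].
\]
Let $x' := x + \beta\rho$ and $k := \varphi_\delta(x')$, and represent $\tilde{A}$
faithfully. A unit vector $\xi$ in the range of $k$ satisfies $\|x'\xi\| \le \delta$, and
so $\|x\xi\| \le \delta + \beta\|\rho\xi\|$. As $2\delta \le |x| +
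2\delta\varphi_{2\delta}(x)$, we obtain
\[
\delta \le \beta\|\rho\xi\| + 2\delta\langle\varphi_{2\delta}(x)\xi, \xi\rangle.
\]
Thus (C2) gives $k \precsim \rho + \varphi_{2\delta}(x)$, and hence
\begin{equation}\label{eq:thin1}
[k] \le \bz + 4[e].
\end{equation}

Now take arbitrary vectors $\xi$ and $\zeta$ in the ranges of $k$ and $e$. Then $\|x\zeta\|
\le 4\delta\|\zeta\|$ and $\beta\zeta = x'\zeta - x\zeta$. So $\beta|\langle\zeta,
\xi\rangle| \le 5\delta\|\zeta\|\|\xi\|$, which gives $\|\xi + \zeta\|^2 \ge
\frac{19}{20}(\|\xi\|^2 + \|\zeta\|^2)$. It follows that
\[
\|x(\xi + \zeta)\| \le (\delta + \beta)\|\xi\| + 4\delta\|\zeta\| \le 2\beta\|\xi + \zeta\|.
\]
Since $\varphi_\eps(x) \ge 1 - |x|/\eps$, we deduce that
\[
\langle\varphi_\eps(x)(\xi + \zeta), \xi + \zeta\rangle
    \ge \tfrac{1}{2}\|\xi + \zeta\|^2 \ge \tfrac{1}{3}(\|\xi\|^2 + \|\zeta\|^2).
\]
Applying (C2) to $k \oplus e$ and the $2 \times 2$ matrix with all entries
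$\varphi_\eps(x)$, we obtain $[k] + [e] \le [\varphi_\eps(x)]$. With \eqref{eq:thin1} this
gives $5[k] \le 4([k] + [e]) + \bz \le 4[\varphi_\eps(x)] + \bz$. Multiplying by $3$ gives
\eqref{eq:thin}.
\end{proof}

In a properly infinite quotient, two small kernels may still span everything. The second
lemma deals with such quotients.

\begin{lemma}\label{lem:room}
Let $B$ be a unital, properly infinite $C^*$-algebra with strict comparison and the Global
Glimm Property. Let $p \in B$ be a full projection, let $x \in B$ be self-adjoint, and let
$\eps, \gamma \in (0,1)$. Then there are a self-adjoint $x' \in B$, a number $\eta > 0$ and
a full projection $q \le p$ such that $\|x' - x\| \le \eps$ and $\|\varphi_\eta(x')q\| \le
5\gamma$.
\end{lemma}
\begin{proof}
If $b \in B_+$ is full, then $(M+1)[1] \le [1] \le M[b]$ for some $M$, and so $[1] \le
[b]$. Hence every full hereditary subalgebra of $B$ contains a projection equivalent to
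$1$.

Put $\beta := \eps/2$ and $\delta := \beta\gamma$. Let $g$ be a continuous real function
with $|g| \le 1/\delta$ and $g(t) = 1/t$ for $|t| \ge \delta$. Let $F$ be the compact set
of $\pi$ for which the spectrum of $\pi(x)$ meets $[-\delta, \delta]$. It is covered by
$\her(\varphi_{2\delta}(x))$. Two applications of Lemma~\ref{lem:gp}, with $F_1 = \hat{B}$
and $F_2 = F$, give a full projection $p_1 \le p$ and an element $c \in
\her(\varphi_{2\delta}(x))$ that peaks on $F$, such that
\[
\|p_1c\| \le \gamma \qquad\text{and}\qquad \|p_1g(x)c\| \le \gamma.
\]
A third application gives projections $p_2, p_3 \le p_1$, both equivalent to $1$, with
$\|p_3g(x)p_2\| \le \gamma$. Let $v$ be an isometry with $vv^* = p_2$, and put
\[
x' := x + \beta(vc + cv^*).
\]

We claim that for each $\pi \in \hat{B}$ there are a unit vector $\xi \in p\Hh_\pi$ and a
vector $\zeta$ with $\|\zeta\| \le 1/\delta$ and $\|x'\zeta - \xi\| \le 3\gamma$. If $\pi
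\in F$, take a unit vector $\zeta_0$ fixed by $c$. Then $\|x\zeta_0\| \le 2\delta$ and
$\|v^*\zeta_0\| \le \gamma$, so $\xi := v\zeta_0$ and $\zeta := \zeta_0/\beta$ have the
required properties. If $\pi \notin F$, then $\pi(g(x))$ is the inverse of $\pi(x)$. Take a
unit vector $\xi \in p_3\Hh_\pi$ and put $\zeta := g(x)\xi$. Then $x'\zeta - \xi =
\beta(vcg(x)\xi + cv^*g(x)\xi)$ has norm at most $2\beta\gamma$. This proves the claim.

With $\eta := \delta\gamma$, the claim gives $\|\varphi_\eta(x')\xi\| \le 3\gamma +
\eta/\delta = 4\gamma$. So Lemma~\ref{lem:positive}, applied to $25\gamma^2 -
\varphi_\eta(x')^2$ and $pBp$, yields a full hereditary subalgebra of $pBp$. Any full
projection $q$ in this subalgebra is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rr1}]
Let $A$ be pure and let $x_1, x_2 \in \tilde{A}$ be self-adjoint. If $A$ is nonunital, we
may assume that their scalar parts are nonzero. By Lemma~\ref{lem:thin}, after an
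arbitrarily small perturbation there exists $\eta_0 > 0$ such that the elements $a_i :=
\varphi_{\eta_0}(x_i)$ belong to $A$ and satisfy $12[a_i] \le [1]$. Put $\bw := [a_1] +
[a_2]$. Then $12\bw \le 2[1]$, so $4\bw \le [1]$ by Lemma~\ref{lem:compare}(i). Fix $\beta
\in (0, 1/2)$ and put $\gamma := \beta/10$.

Let $I$ be the ideal of $\tilde{A}$ generated by $(\gamma^2 - a_1^2 - a_2^2)_+$, and let $B
:= \tilde{A}/I$. Since $I + A = \tilde{A}$, the algebra $B$ is a quotient of $A$. The image
of $a_1^2 + a_2^2$ in $B$ is invertible, so $4[1] \le [1]$ in $\Cu(B)$. Thus $B$ is zero or
properly infinite. In the latter case we apply Lemma~\ref{lem:room} to the image of $x_1$
with $p = 1$, and then to the image of $x_2$ with $p$ the projection just obtained. We lift
the two perturbations to $A$ and decrease $\eta$ if necessary. In either case we obtain
self-adjoint $x_i' \in x_i + A$ and $\eta > 0$ with
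\begin{equation}\label{eq:small}
\eta + \|x_i' - x_i\| \le \gamma\min(\eta_0, 1),
\end{equation}
such that the elements $b_i := \varphi_\eta(x_i')$ satisfy $\|b_iq\| \le \gamma$ in $B$ for
some full projection $q \in B$.

We have $1 - a_i = x_i\psi(x_i)$ for a continuous function $\psi$ with $|\psi| \le
1/\eta_0$. So \eqref{eq:small} gives $\|b_i(1 - a_i)\| \le \gamma$. It also gives $b_i
\precsim a_i$ by (C2), because $a_i \ge 1 - |x_i|/\eta_0$. Every irreducible representation
of $\tilde{A}$ now contains a unit vector $\xi$ with $\|b_i\xi\| \le 2\gamma$ for $i = 1,
2$. Indeed, if the representation kills $I$, we take $\xi$ in the range of $q$. If it does
not, we take $\xi$ with $\|a_1\xi\|^2 + \|a_2\xi\|^2 < \gamma^2$. Hence
\[
r := (9\gamma^2 - b_1^2 - b_2^2)_+
\]
is full in $\tilde{A}$. Moreover $4\bw \le [1] \le [r] + \bw$. Lemma~\ref{lem:compare}(ii),
with $\bu = 2\bw$, gives $b_1 \precsim r$. By (C3) there exists $s_0$ with $s_0^*s_0 = (b_1
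- 1/2)_+$ and $s_0s_0^* \in \her(r)$. Put $s := \sqrt{2}\,s_0\varphi_{\eta/2}(x_1')$. Then
\[
s^*s = \varphi_{\eta/2}(x_1')^2 \qquad\text{and}\qquad \|b_is\| \le 3\gamma \quad\text{for $i = 1, 2$.}
\]

Let $g := 1 + \beta s$ and $x_1'' := (g^{-1})^*x_1'g^{-1}$. The distance from $(x_1'',
x_2')$ to $(x_1, x_2)$ tends to zero with $\beta$. So it remains to show that $(x_1'')^2 +
(x_2')^2$ is invertible. Suppose not. Then some state vanishes on it, so in some
representation there is a nonzero vector $\zeta$ with $x_1''\zeta = x_2'\zeta = 0$. Put
$\xi := g^{-1}\zeta$. Then $x_1'\xi = 0$, so $b_1\xi = s^*s\xi = \xi$, and also $b_2\zeta =
\zeta$. Hence
\[
\beta\|\xi\| = \|s^*\zeta - s^*\xi\| \le \|s^*b_2\zeta\| + \|s^*b_1\xi\|
    \le 3\gamma(\|\zeta\| + \|\xi\|) \le 9\gamma\|\xi\|.
\]
This contradicts $\beta = 10\gamma$.
\end{proof}

\section{Stable rank}\label{sec:sr}
We turn to the stable rank. By exactness, the $K$-theoretic condition below says that all
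index maps $K_1(A/I) \to K_0(I)$ vanish, just as $K_0$-liftability says that all
exponential maps do.

\begin{thm}\label{thm:sr}
Let $A$ be a $C^*$-algebra with strict comparison and the Global Glimm Property.
\begin{itemize}
\item[(1)] The stable rank of $A$ is one if and only if, for every ideal $I$ of $A$, the
    quotient $A/I$ is finite and the map $K_0(I) \to K_0(A)$ is injective.
\item[(2)] If $A$ has a nonzero quotient that is unital and properly infinite, then its
    stable rank is infinite. Otherwise its stable rank is at most two.
\end{itemize}
\end{thm}
\begin{proof}
We start with (1). Stable rank one passes to quotients and matrix algebras and implies
finiteness \cite{Rie1}. If $A$ has stable rank one, then a lift of an invertible matrix
over $\tilde{A}/I$ can be approximated by invertible matrices. So $K_1(\tilde{A}) \to
K_1(\tilde{A}/I)$ is surjective, and $K_0(I) \to K_0(A)$ is injective.

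Conversely, suppose that the two conditions hold, and fix $T \in \tilde{A}$. If $A$ is
nonunital, we may assume that the scalar part of $T$ is nonzero. For small $\eps > 0$ the
elements $f_1 := (2\eps - |T|)_+$ and $f_2 := (2\eps - |T^*|)_+$ then belong to $A$. Modulo
the ideal generated by $f_1$ we have $|T| \ge 2\eps$. By finiteness $T$ is invertible in
this quotient, and so $|T^*| \ge 2\eps$ there. By symmetry, $f_1$ and $f_2$ generate the
same ideal $J$. Thus $X := \overline{f_1J}$ and $Y := \overline{f_2J}$ are full, countably
generated Hilbert $J$-modules, with $\Kk(X) = \her(f_1)$ and $\Kk(Y) = \her(f_2)$.

The contraction $v := T\max(|T|, \eps)^{-1}$ satisfies $vf_1 = f_2v$, $1 - v^*v \in
\her(f_1)$ and $1 - vv^* \in \her(f_2)$. Left multiplication by $v$ defines $V \in \Ll(X,
Y)$, and the unitary matrix
\[
U := \begin{pmatrix} v & (1 - vv^*)^{1/2} \\ -(1 - v^*v)^{1/2} & v^* \end{pmatrix}
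\]
defines a unitary from $X \oplus J$ onto $Y \oplus J$ with $U \equiv V \oplus v^*$. The
image of $v^*$ in $\tilde{A}/J$ is unitary, and by hypothesis its $K_1$-class lifts to
$K_1(\tilde{A})$. So for some $n$ there is an invertible $S \in M_n(\tilde{A})$ with $S -
v^* \oplus 1_{n-1} \in M_n(J)$. Then
\[
G := (U \oplus 1_{J^{n-1}})(1_X \oplus S^{-1}) : X \oplus J^n \to Y \oplus J^n
\]
is invertible and $G \equiv V \oplus 1$. Theorem~\ref{thm:cancel} gives $k \in \Kk(X, Y) =
\overline{f_2Jf_1}$ such that $V + k$ is invertible.

Put $w := v + k \in \tilde{A}$. The element $w^*w - 1$ belongs to $\her(f_1) = \Kk(X)$, so
it has the same nonzero spectrum in $\tilde{A}$ as in $\Ll(X)$. Hence $w^*w$ is invertible
in $\tilde{A}$. So is $ww^*$, by the same argument, and thus $w$ is invertible. Since
$k(|T| - 2\eps)_+ = 0$, the invertible elements $w((|T| - 2\eps)_+ + \eta)$ converge to
$v(|T| - 2\eps)_+$ as $\eta \searrow 0$. This limit is within $2\eps$ of $T$, which proves
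(1).

The first statement of (2) is \cite[Theorem~4.3 and Proposition~6.5]{Rie1}. Suppose that
$A$ has no nonzero unital properly infinite quotient. Then neither does $\tilde{A}$, since
such a quotient has no character and is therefore a quotient of $A$. We first prove the
following claim. Let $b \in A$ be a positive contraction with $(n+1)[b] \le n[1]$ for some
$n$, and let $\eps, \delta \in (0,1)$. Then for each column $T \in \tilde{A}^2$ there
exists $T' \in \tilde{A}^2$ with
\begin{equation}\label{eq:claim}
\|T' - T\| \le \eps \qquad\text{and}\qquad T'^*T' \ge T^*T + \eps^2b - 3\delta.
\end{equation}
To see this, let $r := (\delta^2 - TT^*)_+ \in M_2(\tilde{A})$. Then $2[1] \le [r] + [TT^*]
\le [r] + [1]$. The unit is properly infinite modulo the ideal generated by $r$, so $r$ is
full. Lemma~\ref{lem:compare}(ii), with $\bu = [1]$, gives $b \precsim r$. By (C3) there is
a column $s$ with $s^*s = (b - \delta)_+$ and $ss^* \in \her(r)$. Then $\|T^*s\| \le
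\delta$, and $T' := T + \eps s$ satisfies \eqref{eq:claim}.

Now fix $T \in \tilde{A}^2$, with nonzero scalar part if $A$ is nonunital. For small $\eps$
the elements $k := (1 - T^*T/\eps^2)_+$ and $k' := (1 - T^*T/(2\eps^2))_+$ belong to $A$,
and $k = (2k' - 1)_+$. Apply Lemma~\ref{lem:divide}(i) to $[k']$ and the compact set $\{\pi
: \|\pi(k')\| \ge 1/4\}$. With (C3) and (C4), this gives positive contractions $\rho, e \in
A$ such that
\[
\rho e = e, \qquad 2[\rho] \le [1], \qquad [k] \le n[e] \text{ for some $n$.}
\]
The element $b := (1 - \rho)k(1 - \rho)$ is orthogonal to $e$ and is Cuntz below $k$. So
$(n+1)[b] \le n([b] + [e]) \le n[1]$. Also $k \le 2b + 2\rho$. Applying the claim first to
$\rho$ and then to $b$, we obtain $T''$ within $2\eps$ of $T$ with
\[
T''^*T'' \ge T^*T + \tfrac{1}{2}\eps^2k - 6\delta \ge \tfrac{1}{2}\eps^2 - 6\delta.
\]
For small $\delta$, the element $T''^*T''$ is therefore invertible.
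\end{proof}

For simple algebras the Global Glimm Property is not a restriction, and we obtain the
dichotomy mentioned in the introduction.

\begin{cor}\label{cor:simple}
A simple $C^*$-algebra with strict comparison is purely infinite or has stable rank one. If
it is also separable, unital and infinite-dimensional, then it is pure.
\end{cor}
\begin{proof}
Elementary algebras have stable rank one, so assume that $A$ is simple and non-elementary
with strict comparison. If $A$ is finite, then it has stable rank one by
Theorem~\ref{thm:sr}(1). Otherwise there is a non-unitary isometry $v \in 1 + A$. Put $p :=
1 - vv^*$ and $c := 2 - v - v^*$, both of which belong to $A$. The projections $e_N :=
\sum_{j < N} v^{2j}p(v^*)^{2j}$ satisfy $e_Nce_N = 2e_N$. So (C2) gives $N[p] = [e_N] \le
[(c - 1)_+]$ for all $N$. If $b \in A_+$ is nonzero, then $[(c - 1)_+] \le M[b]$ for some
$M$ by (C4). Strict comparison now gives $N[p] \le [b]$ for all $N$. Since $p$ is full,
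$[b]$ is the largest element of $\Cu(A)$. So $A$ is purely infinite.

Purely infinite algebras are pure. So for the second statement we may assume that $A$ has
stable rank one. Thiel's theorem \cite{Thi} then says that every strictly positive, lower
semicontinuous, affine function on $\QT(A)$ has the form $\tau \mapsto d_\tau(\bz)$. Given
$0 \ne \bx' \ll \bx$ and $n \ge 1$, choose $\bz$ with $d_\tau(\bz) = d_\tau(\bx')/(n +
\frac{1}{2})$ for all $\tau$. These values are finite and nonzero, so (C5) gives $n\bz \le
\bx' \le (n+1)\bz$.
\end{proof}

\begin{cor}\label{cor:Z}
For every $C^*$-algebra $A$, the algebra $A \otimes \Zz$ has real rank $0$ or $1$ and
stable rank $1$, $2$ or $\infty$. If $A$ has stable rank one, then so does $A \otimes \Zz$.
\end{cor}
\begin{proof}
The first statement holds because $A \otimes \Zz$ is pure. Suppose that $A$ has stable rank
one. The ideals of $A \otimes \Zz$ have the form $I \otimes \Zz$, and $K_0(I \otimes \Zz)
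\cong K_0(I)$ naturally in $I$. So the $K$-theoretic condition of Theorem~\ref{thm:sr}(1)
passes from $A$ to $A \otimes \Zz$. Each quotient $(A/I) \otimes \Zz$ embeds in the tensor
product of $A/I$ with a UHF algebra. That tensor product has stable rank one, so $(A/I)
\otimes \Zz$ is finite.
\end{proof}

\section{Examples}\label{sec:examples}
We close with examples that separate the conditions in our theorems, and then return to
higher-rank graphs.

\begin{eg}
None of the three conditions in Theorem~\ref{thm:rr0} follows from the other two. The
algebra $C([0,1]) \otimes \Oo_2$ satisfies (ii) and (iii), because its ideals have trivial
$K$-theory and it is purely infinite. It fails (i), because all nonzero projections in its
stabilisation are full. The purely infinite $2$-graph algebras of \cite[Example~6.1]{PSS}
satisfy (i) and (iii) but are not $K_0$-liftable. The algebra $\Zz$ satisfies (i) and (ii),
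but the image of its $K_0$-group in $\Aff(\QT(\Zz)) = \mathbb{R}$ is $\mathbb{Z}$. All of
these algebras are pure, so by Theorem~\ref{thm:rr1} they have real rank exactly one.
\end{eg}

\begin{eg}
The two conditions in Theorem~\ref{thm:sr}(1) are also independent. The simple algebra
$\Oo_2 \otimes \Kk$ satisfies the $K$-theoretic condition but is not finite, and its stable
rank is two. Now let $D$ be simple, unital, finite and $\Zz$-stable, and put $A := C([0,1])
\otimes D$. The quotients of $A$ are the algebras $C(Y) \otimes D$ with $Y \subseteq [0,1]$
closed, and they are finite. If $K_1(D) = 0$, then they all have trivial $K_1$-groups,
since each $Y$ is a decreasing intersection of finite unions of intervals. So $A$ has
stable rank one. If $K_1(D) \ne 0$, then $K_1(A) \to K_1(C(\{0,1\}) \otimes D)$ is not
surjective, and $A$ has stable rank two. For earlier results on this example see
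\cite{NOP}.
\end{eg}

\begin{eg}
The standing hypotheses cannot simply be omitted. The algebra $\CC$ has strict comparison
and real rank zero, but fails Theorem~\ref{thm:rr0}(iii). Villadsen's simple algebras
\cite{Vil} have the Global Glimm Property and arbitrarily large finite stable rank. Our
results say nothing about algebras with elementary subquotients, and for non-simple
algebras we have not proved that purity in Theorem~\ref{thm:rr1} can be weakened to the
hypotheses of the other two theorems.
\end{eg}

Let $\Lambda$ be a row-finite $2$-graph with no sources. For a saturated hereditary set $H
\subseteq \Lambda^0$, let $H_1(j^H)$ be the map induced by the inclusion $H\Lambda
\subseteq \Lambda$ on the first homology groups of the Evans complexes, as in
\cite[Section~4]{PSS}.

\begin{cor}
Suppose that $C^*(\Lambda)$ is pure. Then its real rank is zero if $\Lambda$ is strongly
aperiodic, every $H_1(j^H)$ is injective, and $C^*(\Lambda)$ satisfies
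Theorem~\ref{thm:rr0}(iii). In all other cases its real rank is one.
\end{cor}
\begin{proof}
The first two conditions are necessary for real rank zero by \cite[Theorem~4.3(2)]{PSS},
and the third is necessary by Theorem~\ref{thm:rr0}. Conversely, if $\Lambda$ is strongly
aperiodic, then every ideal of $C^*(\Lambda)$ is generated by the vertex projections of a
saturated hereditary set \cite[Corollary~3.9]{PSS}. Injectivity of the maps $H_1(j^H)$ is
then equivalent to $K_0$-liftability by \cite[Lemma~4.7]{PSS}. So Theorem~\ref{thm:rr0}
applies. The last statement follows from Theorem~\ref{thm:rr1}.
\end{proof}

\end{document}
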